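# The sample complexity of learning Ising models and Markov random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\Theta(e^{4\lambda}\alpha^{-2}\log(p/\delta))$ samples are necessary and sufficient to learn a $p$-spin Ising model of width $\lambda$ at resolution $\alpha$ with failure probability $\delta$. The constants are universal, no degree bound is assumed, and the algorithm runs in polynomial time. The best previous efficient bound scaled as $e^{8\lambda}\alpha^{-4}$. We also determine the sample complexity for bounded-degree models, which settles the value of an exponent left open by Santhanam and Wainwright and by Lokhov, Vuffray, Misra and Chertkov. For Markov random fields of order $t$ over a fixed alphabet, the answer is $\Theta(e^{2t\lambda}\alpha^{-2}\log(p/\delta))$.

## 1. Introduction

An Ising model is a distribution on $\{\pm1\}^p$ of the form
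$$P(x)\propto\exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_ih_ix_i\Big).$$
Its *width* is $\max_i(|h_i|+\sum_j|J_{ij}|)$, and its graph has an edge wherever $J_{ij}\neq0$. We are given independent samples from a model of width at most $\lambda$. We want to estimate every coupling to within $\epsilon$, or to recover the graph when all nonzero couplings have magnitude at least $\alpha$. The allowed failure probability is $\delta\le 1/3$. As usual, the learner knows the bounds that define the class.

### 1.1 Previous results

**Efficient algorithms, bounded degree.** Suppose the degree is at most $d$, $|J_{ij}|\le\beta$ and $|h_i|\le h$. After Bresler's algorithm [2], Vuffray, Misra, Lokhov and Chertkov [11, 15] showed that $\mathrm{poly}(d)\,e^{6(d\beta+h)}\alpha^{-2}\log(p/\delta)$ samples suffice.

**Efficient algorithms, bounded width.** Klivans and Meka [10] removed the degree bound, at the price of a factor $\epsilon^{-4}$. Wu, Sanghavi and Dimakis [17] obtained $O(\lambda^2e^{12\lambda}\epsilon^{-4}\log(p/\delta))$. The best bound I know is due to Vuffray, Misra and Lokhov [16]:
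$$O\big(\lambda^2(1+\lambda)^2e^{8\lambda}\epsilon^{-4}\log(p/\delta)\big).$$
It is still the benchmark in 2026 [8]; see also the discussion in [5].

For interactions of order $t$, the bound in [16] scales as $e^{4t\lambda}\epsilon^{-4}$, improving on [6, 10]. For pairwise models over an alphabet of size $k$, the bound in [17] is $O(\lambda^2k^4e^{14\lambda}\epsilon^{-4}\log(pk/\delta))$, against a lower bound of order $k^2$.

**Information-theoretic bounds.** Santhanam and Wainwright [13] proved that $\Omega(\alpha^{-2}\log p)$ samples are necessary, as is exponential growth in $\lambda$. For zero fields, their exhaustive-search decoder uses $O(\lambda^2e^{4\lambda}\alpha^{-4}\log(p/\delta))$ samples. The tree construction of Bresler and Karzand [3] gives a lower bound of order $e^{2\lambda}\alpha^{-2}\log p$.

Lokhov et al. [11] write the optimal sample size as proportional to $e^{c_*(d\beta+h)}$. They record that $c_*\in[1,4]$ and that its precise value is unknown.

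### 1.2 New results

Throughout, $C,c$ denote positive universal constants, and $C_t,c_t$ depend only on $t$. Running times count real arithmetic operations, including exponentials, and $n$ is the sample size.

**Theorem 1 (bounded width).** *Let $p\ge4$ and $0<\alpha\le\min(1,\lambda/2)$. For Ising models of width at most $\lambda$, consider two tasks:*

- *recovering the graph when all nonzero couplings have magnitude at least $\alpha$;*
- *estimating all couplings to within $\alpha/3$, with no such assumption.*

*Both have sample complexity*
$$\Theta\big(e^{4\lambda}\alpha^{-2}\log(p/\delta)\big),$$
*with universal constants. The upper bound is attained in time $p^3\,\mathrm{poly}(n)$. The lower bound holds already for zero-field ferromagnets of degree two.*

**Theorem 2 (bounded degree).** *Let $d\ge3$, $p\ge4d^2$, $h\ge0$ and $0<\alpha\le\min(1,\beta)$. Consider Ising models of degree at most $d$ with $|h_i|\le h$ and with $\alpha\le|J_{ij}|\le\beta$ on edges. The sample complexity of graph recovery is*
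$$\Theta\big(e^{4((d-1)\beta+h)}\alpha^{-2}\log(p/\delta)\big),$$
*with universal constants. The upper bound is attained in time $p^3\,\mathrm{poly}(n)$.*

Thus the smallest exponent valid for all degrees is $c_*=4$. For zero fields, with $d$ and $\alpha$ fixed and $\beta\to\infty$, the exponent is exactly $4(1-1/d)$.

A *Markov random field of order $t\ge2$* on $[k]^p$, $k\ge2$, is a distribution
$$P(x)\propto e^{H(x)},\qquad H(x)=\sum_{1\le|T|\le t}W_T(x_T),$$
where each $W_T$ with $|T|\ge2$ sums to zero in each of its arguments. It has width at most $\lambda$ if
$$\sum_{T\ni i}\ \max_{x_T:\,x_i=a}|W_T(x_T)|\le\lambda\qquad\text{for all } i\in[p],\ a\in[k].$$
This agrees with the definitions in [10, 17] and with the Ising case. The graph joins $i$ and $j$ if $W_T\ne0$ for some $T\ni i,j$.

Call a set $S$ with $2\le|S|\le t$ *exposed* if $W_T=0$ for all $T\supsetneq S$. Every set of size $t$ is exposed. The model is *$\alpha$-identifiable* if every exposed $S$ has $W_S=0$ or $\|W_S\|_\infty\ge\alpha$. This is the usual nondegeneracy condition [6, 10].

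**Theorem 3 (all orders).** *Consider fields of order $t$ and width at most $\lambda$ on $[k]^p$.*

*(a) For $0<\epsilon\le1$, there is an algorithm that uses*
$$n\le C_t\,k^te^{2t\lambda}\epsilon^{-2}\big(k^{t-1}+\log(p/\delta)\big)$$
*samples and time $p^{2t-1}\mathrm{poly}(n)$. With probability at least $1-\delta$, its output satisfies $\|\hat W_S-W_S\|_\infty\le\epsilon$ for every exposed $S$. With $\epsilon=\alpha/3$, it recovers the graph of an $\alpha$-identifiable model. These guarantees persist if the samples are i.i.d. from any distribution within total variation distance $c_t\epsilon k^{-t}e^{-2t\lambda}$ of $P$.*

*(b) Let $p\ge t$ and $0<\alpha\le2^{-t}\min(1,\lambda)$. Recovering the graph of an $\alpha$-identifiable model requires $c_tk^te^{2t\lambda}\alpha^{-2}\log(p/\delta)$ samples. Moreover, there are two such models with different graphs within total variation distance $C_t\alpha k^{-t}e^{-2t\lambda}$.*

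The sample bounds match whenever $k^{t-1}=O(\log(p/\delta))$, and so for every fixed alphabet. The tolerance to misspecification is optimal for all $k$.

For pairwise models, we can also keep the quadratic running time of earlier algorithms and obtain the optimal powers of $k$ and $\epsilon$ for every alphabet.

**Theorem 4 (quadratic time).** *For $t=2$ and $0<\epsilon\le1$, all pair interactions can be estimated entrywise to within $\epsilon$ from $Ck^2e^{C\lambda}\epsilon^{-2}\log(pk/\delta)$ samples, in time $p^2\,\mathrm{poly}(n)$.*

### 1.3 Method

Our method resembles the two-stage scheme of Xue, Zou and Cai [18], which builds on Zou and Li [19]. They work with conditional likelihoods, in which the partition function cancels. They show that one reweighted convex program, started from a crude $\ell_1$ pilot estimate, already performs as well as an oracle. Their theory assumes sparsity and conditions on the Hessian, and does not address worst-case sample complexity.

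In our method the pilot reweights the samples instead of the penalty. Three observations make this optimal, which we describe for Ising models.

1. A coupling is determined by the average energy costs of flipping one or both of its spins. A double flip may have probability $e^{-4\lambda}$. However, its cost is the sum of the two single-flip costs plus a constant. The pilot therefore needs only single flips, which have probability $\Omega(e^{-2\lambda})$.
2. The pilot's error enters the second stage only through its variance. This turns $\epsilon^{-4}$ into $\epsilon^{-2}$.
3. Rare, large errors of the pilot would be amplified exponentially. We remove them with a convex filter whose $\ell_1$ radius does not grow with $\lambda$.

The cancellation in the second observation is the principle behind doubly robust and debiased estimation [4, 14]. Our pilot loss is the likelihood-ratio loss of [12], a relative of interaction screening [15]. The filter objective resembles least-squares importance fitting [9].

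## 2. Interactions as mean log-ratios

Fix $S$ with $2\le|S|\le t$ and a reference configuration $o\in[k]^S$. Let $Z=X_{S^c}$, and let $Q$ be the law of $Z$ given $X_S=o$. For $a\in[k]^S$, define
$$f_a(z)=\log\frac{P(a,z)}{P(o,z)}=H(a,z)-H(o,z),\qquad m(a)=E_Qf_a .$$

Let $\Pi=\prod_{i\in S}(\mathrm{Id}-\mathrm{avg}_i)$, where $\mathrm{avg}_i$ averages uniformly over the $i$th coordinate. The operator $\Pi$ fixes $W_S$ and annihilates every function that does not depend on some coordinate in $S$. Hence, for exposed $S$,
$$W_S=\Pi m,\qquad\text{and}\qquad\|\Pi u\|_\infty\le2^t\|u\|_\infty\ \text{ for all }u. \tag{1}$$

Let $\mathcal D$ be the set of $\pm1$-valued functions of $z$ that depend on at most $t-1$ coordinates. It includes the two constants, and $\log|\mathcal D|\le t\log p+k^{t-1}$. Let $\|g\|$ be the least $r$ with $g\in r\cdot\mathrm{conv}(\mathcal D)$. Then $\|g\|_\infty\le\|g\|$, with equality if $g$ depends on at most $t-1$ coordinates.

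Write $\mathrm{dist}$ for Hamming distance. Only terms $W_T$ with $T$ meeting $\{i:a_i\ne o_i\}$ contribute to $f_a$, and each involves at most $t-1$ coordinates of $z$. The width bound therefore gives
$$\|f_a\|\le2\lambda\,\mathrm{dist}(a,o). \tag{2}$$

Now suppose $\mathrm{dist}(a,o)=t$, so that $|S|=t$. For $I\subseteq S$, let $a^I$ agree with $a$ on $I$ and with $o$ elsewhere. The sum $\sum_{I\subseteq S}(-1)^{t-|I|}H(a^I,z)$ cancels every $W_T$ other than $W_S$. Therefore
$$f_a-\sum_{I\subsetneq S}(-1)^{t-|I|+1}f_{a^I}\quad\text{is constant in }z. \tag{3}$$

## 3. Estimating a mean log-ratio

In this section, $Z$ is a subvector of $X$, and $A,B$ are disjoint events with
$$P(B,Z=z)=e^{f(z)}P(A,Z=z).$$
Put $\pi=P(A)$, and let $Q$ be the law of $Z$ given $A$. Writing $E$ for expectation under $P$, every function $u$ satisfies
$$E[1_Be^{-f}u(Z)]=E[1_Au(Z)]=\pi E_Qu. \tag{4}$$

Let $\hat E$ be the empirical mean over $n$ i.i.d. samples from a distribution $\tilde P$ with $\mathrm{TV}(\tilde P,P)\le\zeta$. Fix $L\ge\max(1,\log|\mathcal D|)$. For $b\ge1$, set
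$$\sigma(b)=\sqrt{\frac{bL}{\pi n}}+\frac{bL}{\pi n}+\frac{b\zeta}{\pi}.$$
Note that $1/n\le\pi\sigma(1)$, and $\sigma(ub)\le u\sigma(b)$ for $u\ge1$.

**Lemma 1.** *Let $w$ be a fixed function with $0\le w\le b$ and $Ew\le8\pi$. Let $\ell:[-1,1]\to[-1,1]$ be 2-Lipschitz. With probability at least $1-e^{-L}$,*
$$\sup_{\|g\|\le1}\big|(\hat E-E)[w\,\ell(g(Z))]\big|\le C\pi\sigma(b).$$
*For a single fixed $g$, this holds for every $L\ge1$.*

*Proof.* Let $\tilde E$ denote expectation under $\tilde P$, and let $\Gamma$ be the supremum with $\tilde E$ in place of $E$. Each function in the class is bounded by $b$ and has second moment at most $\tilde Ew^2\le v:=8b\pi+b^2\zeta$.

Let $w_s,z_s$ be the values of $w,Z$ on sample $s$, and let $\xi_s$ be independent random signs. Apply symmetrization, and then the contraction principle to the 2-Lipschitz maps $u\mapsto w_s(\ell(u/w_s)-\ell(0))$, omitting samples with $w_s=0$. This gives
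$$\mathbb E\,\Gamma\le C\,\mathbb E\max_{\psi\in\mathcal D}\Big|\frac1n\sum_s\xi_sw_s\psi(z_s)\Big|\le C\sqrt{vL/n}.$$
The term involving $\ell(0)$ is covered by $\psi=1$. The last step uses the sub-Gaussian maximal inequality and Jensen's inequality.

Talagrand's inequality, in Bousquet's form, gives
$$\Gamma\le2\,\mathbb E\,\Gamma+C\sqrt{vL/n}+CbL/n$$
with probability at least $1-e^{-L}$. See [1, Chapters 2, 11 and 12] for these standard tools.

Replacing $\tilde E$ by $E$ costs at most $2b\zeta$, and $b\sqrt{\zeta L/n}\le b\zeta+bL/n$. This proves the bound. For a single $g$, use Bernstein's inequality instead. ∎

### 3.1 The pilot

**Lemma 2.** *Suppose $\|f\|\le\Lambda_0$. Let $\hat f$ minimize*
$$\hat E[1_Be^{-g}+1_Ag]\quad\text{over }\|g\|\le\Lambda_0$$
*to within $1/n$. With probability at least $1-3e^{-L}$,*
$$E_Q(f-\hat f)^2\le C(1+\Lambda_0)^2\sigma(e^{\Lambda_0}).$$

*Proof.* Put $w=1_Be^{-f}$, $\Delta=f-\hat f$ and $\sigma=\sigma(e^{\Lambda_0})$. Then $w\le e^{\Lambda_0}$, $Ew=\pi$ and $\|\Delta\|\le2\Lambda_0$. Comparing the objective at $\hat f$ and at $f$ gives
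$$\hat E[w(e^\Delta-1-\Delta)]\le\hat E[(1_A-w)\Delta]+1/n.$$
By (4) and two applications of Lemma 1, the right side is at most $C(1+\Lambda_0)\pi\sigma$.

Since $e^u-1-u\ge u^2/(2+|u|)$ for all real $u$, we obtain $\hat E[w\Delta^2]\le C(1+\Lambda_0)^2\pi\sigma$. Finally, (4) and Lemma 1 with $\ell(u)=u^2$ give
$$\pi E_Q\Delta^2\le\hat E[w\Delta^2]+C\Lambda_0^2\pi\sigma.\qquad∎$$

### 3.2 The reweighted step

Let $g$ be a fixed function, intended to approximate $f$ up to an additive constant. Choose parameters $K\ge1$, $\tau\ge2$, $\Lambda\ge0$ and $\epsilon\in(0,1]$, and put
$$r=1+\frac{2K}{\tau},\qquad\eta=\frac{\epsilon e^{-\tau}}{4r}. \tag{5}$$
For real $\mu$, define
$$w_\mu=1_B\min\big(e^{-g-\mu},\,e^{\Lambda+2}\big),\qquad 
V(\mu)=\min_{\|\phi\|\le r}\hat E\big[w_\mu\phi_+^2+1_A(1-2\phi)\big], \tag{6}$$
where $\phi_+=\max(\phi,0)$. The minimization is a convex program, and $V$ is nonincreasing.

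Compute $V$ to within $1/n$ on the grid $\epsilon\mathbb Z\cap[-K-2,K+2]$. Let $\hat\mu$ be the smallest grid point whose computed value is nonpositive. Output
$$\hat m=\hat\mu+\hat E[1_Ag]\big/\hat E[1_A],$$
or zero if this is undefined.

**Lemma 3.** *There is a universal $c_0>0$ with the following property. Suppose*
$$\|f\|+\|g\|\le K,\qquad\mathrm{Var}_Q(f-g)\le\eta,\qquad r^2\sigma(e^\Lambda)+K\sigma(1)\le c_0\epsilon. \tag{7}$$
*Then, with probability at least $1-4e^{-L}$:*

*(i) $\hat m\le E_Qf+3\epsilon$;*

*(ii) if $Q(f<-\Lambda)\le\eta$, then also $\hat m\ge E_Qf-3\epsilon$.*

*If $\tau\ge2K$, one may fix $\phi\equiv1$ in (6). The conclusions then hold for every $L\ge1$.*

*Proof.* Let $\mu^*=E_Q(f-g)$ and $D=f-g-\mu^*$. Then
$$|\mu^*|\le K,\qquad\|D\|\le2K,\qquad E_QD=0,\qquad E_QD^2\le\eta.$$
Apply Lemma 1 with weight $1_A$, once with $\ell\equiv1$ and once with $\ell(u)=u$. It shows that $\hat E[1_A(1-2\phi)]$ is within $C\pi r\sigma(1)$ of its population value, uniformly over $\|\phi\|\le r$. For small $c_0$, it also gives
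$$\big|\hat E[1_Ag]/\hat E[1_A]-E_Qg\big|\le CK\sigma(1)\le\epsilon. \tag{8}$$

*Step 1: $V(\mu^*+\epsilon)\le-\pi\epsilon/6$.*

Take $\mu=\mu^*+\epsilon$, so that $w_\mu\le1_Be^{-f}e^{D-\epsilon}$. The function $\phi=1-D/\tau$ is feasible. With $\theta=1-2/\tau\in[0,1)$, the inequality $1-u\le e^{-u}$ and Taylor's theorem give
$$e^D\phi_+^2\le e^{\theta D}\,1\{D\le\tau\}\le1+\theta D+\tfrac12e^\tau D^2. \tag{9}$$
By (4) and (5),
$$E[w_\mu\phi_+^2]\le\pi e^{-\epsilon}(1+\epsilon/2)\le\pi(1-\epsilon/3),\qquad E[1_A(1-2\phi)]=-\pi.$$
Apply Lemma 1 with $\ell\equiv1$ to the fixed weight $w_\mu\phi_+^2\le r^2e^{\Lambda+2}$. We obtain
$$V(\mu)\le-\pi\epsilon/3+C\pi r^2\sigma(e^\Lambda)\le-\pi\epsilon/6.$$

*Step 2: under the hypothesis of (ii), $V(\mu^*-\epsilon)\ge\pi\epsilon/6$.*

Take $\mu=\mu^*-\epsilon$, and define
$$\rho=1\{f\ge-\Lambda\}\,e^{\epsilon+\min(D,1)},\qquad w'=1_Be^{-f}\rho.$$
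Then $w'\le w_\mu\le e^{\Lambda+2}$ and $Ew'\le e^2\pi\le8\pi$. Lemma 1 with weight $w'$ and $\ell(u)=u_+^2$ gives
$$V(\mu)\ge\pi\min_{\|\phi\|\le r}E_Q[\rho\phi_+^2+1-2\phi]-C\pi r^2\sigma(e^\Lambda).$$

For $|\phi|\le r$, we have the pointwise bounds
$$2\phi-\rho\phi_+^2\le\min(1/\rho,\,2r)\le e^{-\epsilon}(1-D+6rD^2)+2r\,1\{f<-\Lambda\}.$$
The first follows by completing the square. For the second there are three cases.

- If $f<-\Lambda$, use $1-D+6rD^2>0$.
- If $f\ge-\Lambda$ and $D\ge-1$, use $e^{-\min(D,1)}\le1-D+D^2$.
- If $D<-1$, use $2r\le6r/e$.

Taking expectations,
$$E_Q[\rho\phi_+^2+1-2\phi]\ge1-e^{-\epsilon}-8r\eta\ge(1-e^{-1}-2e^{-2})\epsilon\ge\epsilon/3.$$
Together with (7), this proves Step 2.

*Conclusion.* The computational error satisfies $1/n\le\pi\sigma(1)<\pi\epsilon/6$. By monotonicity of $V$, Step 1 gives $\hat\mu\le\mu^*+2\epsilon$. Under the hypothesis of (ii), Step 2 gives $\hat\mu>\mu^*-\epsilon$. Now use (8).

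If $\tau\ge2K$, then $D\le\tau$ everywhere, so (9) holds with $\phi\equiv1$ and $\theta=1$. With this choice of $\phi$, Lemma 1 is used only for single fixed functions. ∎

## 4. Upper bounds

### 4.1 Proof of Theorem 3(a)

Choose $L=C_t(k^{t-1}+\log(p/\delta))$ so that $L\ge\log|\mathcal D|$ and $8(pk)^te^{-L}\le\delta$. Let $M$ be a large constant depending on $t$. Use three independent batches of $n$ samples, with
$$n=\lceil Mk^te^{2t\lambda}L/\epsilon^2\rceil,\qquad\zeta\le\epsilon k^{-t}e^{-2t\lambda}/M.$$

**Algorithm.** For each $S$ with $2\le|S|\le t$, do the following.

1. Let $o$ be the most frequent value of $X_S$ in the first batch. Below, $A=\{X_S=o\}$ and $B=\{X_S=a\}$.
2. For each $a$ with $1\le\mathrm{dist}(a,o)<t$, compute the pilot $\hat f_a$ of Lemma 2 from the second batch, with $\Lambda_0=2(t-1)\lambda$. Put $\hat f_o=0$.
3. Put $g_a=\hat f_a$ if $\mathrm{dist}(a,o)<t$. Otherwise put
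$$g_a=\sum_{I\subsetneq S}(-1)^{t-|I|+1}\hat f_{a^I}.$$
4. For each $a\ne o$, compute $\hat m(a)$ from the third batch as in Section 3.2, with
$$g=g_a,\qquad\Lambda=2t\lambda,\qquad K=2^{t+1}t(1+\lambda),\qquad\tau=2+\lambda/2.$$
5. Put $\hat m(o)=0$ and output $\hat W_S=\Pi\hat m$.

**Correctness.** The value $o$ has empirical frequency at least $k^{-t}$. A value with $P$-probability below $k^{-t}/4$ has $\tilde P$-probability at most $k^{-t}/2$. By the Chernoff bound, it reaches frequency $k^{-t}$ with probability at most $e^{-nk^{-t}/6}\le e^{-L}$. We may therefore assume $\pi\ge k^{-t}/4$, which gives
$$\sigma(b)\le10\,\epsilon\sqrt{be^{-2t\lambda}/M}\qquad\text{for }1\le b\le e^{2t\lambda}. \tag{10}$$

We check the three conditions in (7). The norm condition follows from (2) and the constraint on the pilots. Since $K/\tau\le C_t$, we have
$$r\le C_t,\qquad\eta\ge c_t\epsilon e^{-\lambda/2}.$$
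Lemma 2, (3) and (10) give
$$\mathrm{Var}_Q(f_a-g_a)\le C_t(1+\lambda)^2e^{-\lambda}\epsilon/\sqrt M.$$
The function $(1+\lambda)^2e^{-\lambda/2}$ is bounded. Hence this variance is at most $\eta$ once $M$ is large, uniformly in $\lambda$. Likewise,
$$r^2\sigma(e^\Lambda)+K\sigma(1)\le C_t\big(1+(1+\lambda)e^{-t\lambda}\big)\epsilon/\sqrt M\le c_0\epsilon.$$

By (2), $f_a\ge-\Lambda$ everywhere. Conditionally on the first two batches, Lemma 3 therefore gives $|\hat m(a)-m(a)|\le3\epsilon$. The total failure probability over all $S$ and $a$ is at most $8(pk)^te^{-L}\le\delta$. By (1), every exposed $S$ satisfies $\|\hat W_S-W_S\|_\infty\le3\cdot2^t\epsilon$. Rescaling $\epsilon$ proves the estimation claim.

To recover the graph, use accuracy $\alpha/3$, and join $i,j$ if some $S\ni i,j$ has $\|\hat W_S\|_\infty>\alpha/2$. If $i,j$ are not adjacent, every such $S$ is exposed and has $W_S=0$. If they are adjacent, take an inclusion-maximal $S\ni i,j$ with $W_S\ne0$. It is exposed, so $\|W_S\|_\infty\ge\alpha$. The rule is correct in both cases.

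**Running time.** Solve both convex programs by the Frank–Wolfe method. After $N$ steps its error is at most $2C_f/(N+2)$, where $C_f$ is the curvature constant of the objective [7, Theorem 1]. Here $C_f\le4\Lambda_0^2e^{\Lambda_0}$ for the pilot, and $C_f\le8r^2e^{\Lambda+2}$ for (6). So $\mathrm{poly}(n)$ steps give accuracy $1/n$, and each solution combines $\mathrm{poly}(n)$ elements of $\mathcal D$.

Each step maximizes a linear form $\sum_su_s\psi(z_s)$ over $\psi\in\mathcal D$. To do this, enumerate the sets of at most $t-1$ coordinates. For each set, group the samples by their values on it, and let $\psi$ be the sign of each group's sum. This takes time $p^{t-1}\mathrm{poly}(n)$.

There are at most $p^t$ sets $S$, each with $\mathrm{poly}(n)$ configurations and grid points. The total time is $p^{2t-1}\mathrm{poly}(n)$. ∎

The case $k=t=2$ is the upper bound of Theorem 1.

### 4.2 The upper bound of Theorem 2

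Let $\kappa=(d-1)\beta+h$. Since $d\ge3$, the width is at most $\kappa+\beta\le3\kappa/2$.

Fix $S=\{i,j\}$. Write $f_{10},f_{01},f_{11}$ for the log-ratios obtained from $o$ by flipping spin $i$, spin $j$, or both. Direct calculation gives
$$f_{11}=f_{10}+f_{01}+\omega,\qquad\omega=4o_io_jJ_{ij}.$$
By (2), $\|f_{10}\|,\|f_{01}\|\le3\kappa$.

If $ij$ is an edge, then $f_{11}\ge-4\kappa$. This is because the double flip leaves $J_{ij}x_ix_j$ unchanged, and each endpoint has at most $d-1$ other neighbours. For a non-edge this bound can fail, so we add a check.

Run steps 1–4 of the algorithm with $\zeta=0$, $L=C\log(p/\delta)$ and
$$\epsilon=\alpha/5,\qquad n=\lceil Me^{4\kappa}L/\epsilon^2\rceil,$$
$$\Lambda_0=3\kappa,\qquad\Lambda=4\kappa+2,\qquad K=1+12\kappa,\qquad\tau=2+\kappa/4.$$
As before, we may assume $\pi\ge1/16$. Then $\sigma(b)\le C\epsilon\sqrt{be^{-4\kappa}/M}$ for $1\le b\le e^\Lambda$. Also $r\le C$ and $\eta\ge c\epsilon e^{-\kappa/4}$.

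For a large universal $M$, Lemma 2 shows that both pilots have mean squared error at most
$$C(1+\kappa)^2e^{-\kappa/2}\epsilon/\sqrt M\le\eta/16.$$
So $g=\hat f_{10}+\hat f_{01}$ satisfies $E_Q(g-f_{10}-f_{01})^2\le\eta/4$. By Markov's inequality,
$$Q(|g-f_{10}-f_{01}|>1)\le\eta/4. \tag{11}$$
Also $r^2\sigma(e^\Lambda)+K\sigma(1)\le C\epsilon/\sqrt M$, so (7) holds for all three flips.

Put $\hat\omega=\hat m_{11}-\hat m_{10}-\hat m_{01}$. Since $9\epsilon<2\alpha$, Lemma 3 gives
$$\hat\omega<\omega+2\alpha,\qquad\text{and}\qquad\hat\omega>\omega-2\alpha\ \text{ if }\ Q(f_{11}<-\Lambda)\le\eta. \tag{12}$$

Let $q=Q(g<-4\kappa-1)$, and let $\hat q$ be the corresponding frequency among the third-batch samples in $A$. By Lemma 1, $|\hat q-q|\le C\sigma(1)\le\eta/4$. With probability at least $1-\delta$, all these statements hold for all pairs.

Declare $ij$ an edge if $\hat\omega\ge2\alpha$, or if both $\hat\omega\le-2\alpha$ and $\hat q\le\eta/2$. There are three cases.

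- *An edge with $\omega\ge4\alpha$.* Since $f_{11}\ge-4\kappa$, (12) gives $\hat\omega>2\alpha$.
- *An edge with $\omega\le-4\alpha$.* Then $\hat\omega<-2\alpha$. Also $f_{10}+f_{01}=f_{11}-\omega\ge-4\kappa$. So (11) gives $q\le\eta/4$, and hence $\hat q\le\eta/2$.
- *A non-edge.* Here $\omega=0$, so $\hat\omega<2\alpha$. If $\hat q\le\eta/2$, then $q\le3\eta/4$, and (11) gives $Q(f_{11}<-\Lambda)\le\eta$. Then (12) gives $\hat\omega>-2\alpha$.

The decision is correct in each case. The running time is bounded as in Section 4.1. ∎

### 4.3 Proof of Theorem 4

We share the pilots between pairs and omit the filter. Use two batches of
$$n=\lceil Mk^2e^{M\lambda}\epsilon^{-2}\log(pk/\delta)\rceil$$
samples, where $M$ is a large universal constant.

Changing one coordinate changes $P$ by a factor of at most $e^{2\lambda}$. So each symbol at each site has probability at least $e^{-2\lambda}/k$, conditionally on any other sites.

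For each $i$ and $a$, let $u_{i,a}(x_{-i})=H(a,x_{-i})-H(1,x_{-i})$. Let $Q_i$ be the law of $X_{-i}$ given $X_i=1$. Put $\hat u_{i,1}=0$. For $a\neq1$, apply Lemma 2 to the first batch with
$$A=\{X_i=1\},\quad B=\{X_i=a\},\quad Z=X_{-i},\quad\Lambda_0=2\lambda,\quad L=C(k+\log(pk/\delta)).$$
Since $kL\le Ck^2\log(pk/\delta)$, with probability at least $1-\delta/2$ every pilot satisfies
$$E_{Q_i}(u_{i,a}-\hat u_{i,a})^2\le\eta_0:=C(1+\lambda)^2e^{(2-M/2)\lambda}\epsilon/\sqrt M.$$

For $S=\{i,j\}$, take $o=(1,1)$, so that $\pi\ge e^{-4\lambda}/k^2$. Each $u_{i,a}$ is a sum of functions of one variable. Hence $f_{(a,a')}$ differs by a constant from $\mathrm{avg}_j\,u_{i,a}+\mathrm{avg}_i\,u_{j,a'}$. Define
$$g_{(a,a')}=\mathrm{avg}_j\,\hat u_{i,a}+\mathrm{avg}_i\,\hat u_{j,a'},$$
which has norm at most $4\lambda$. For every value of $x_j$,
$$\frac{Q(z)}k=\frac{Q_i(z,1)}{k\,Q_i(X_j=1)}\le e^{4\lambda}Q_i(z,x_j).$$
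Jensen's inequality now gives $\mathrm{Var}_Q(f_{(a,a')}-g_{(a,a')})\le4e^{4\lambda}\eta_0$.

Apply the last assertion of Lemma 3 to the second batch, with
$$\phi\equiv1,\qquad K=1+8\lambda,\qquad\tau=2K,\qquad\Lambda=4\lambda,\qquad L=C\log(pk/\delta).$$
Here $r=2$ and $\eta=\epsilon e^{-2-16\lambda}/8$. Also
$$r^2\sigma(e^\Lambda)+K\sigma(1)\le C(1+\lambda)e^{(4-M/2)\lambda}\epsilon/\sqrt M.$$
So (7) holds for large $M$, and $f_{(a,a')}\ge-\Lambda$ by (2). A union bound and (1) give error at most $12\epsilon$ for all pairs. Rescale $\epsilon$.

There are at most $pk$ pilots, each computed in time $p\,\mathrm{poly}(n)$. Each combines $\mathrm{poly}(n)$ elements of $\mathcal D$, so the second stage takes time $\mathrm{poly}(n)$ per pair. ∎

## 5. Lower bounds

**Lemma 4.** *Let $R$ and $R'\propto Re^G$ be distributions, where $|G|\le\gamma\le4$ and $R(G\ne0)\le q$. Then $\mathrm{TV}(R,R')\le C\gamma q$.*

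*Let $P_0=R^{\otimes N}$, and for $1\le j\le N$ let $P_j$ be obtained by replacing the $j$th factor by $R'$. Any procedure that identifies $j\in\{0,\dots,N\}$ with error probability at most $\delta\le1/3$ under every $P_j$ needs*
$$n\ge\frac{c\log(N/\delta)}{\gamma^2q}$$
*samples.*

*Proof.* We have $|e^G-1|\le C\gamma\,1\{G\ne0\}$ and $E_Re^G\ge e^{-4}$. These give the total variation bound, and also
$$\mathrm{KL}(R'\|R)\le\frac{\mathrm{Var}_R(e^G)}{(E_Re^G)^2}\le C\gamma^2q.$$

Some $j\ge1$ is output with probability at most $\delta/N$ under $P_0$. It is output with probability at least $2/3$ under $P_j$. By data processing,
$$n\,\mathrm{KL}(R'\|R)\ge\mathrm{KL}\big(\mathrm{Ber}(\tfrac23)\,\|\,\mathrm{Ber}(\tfrac\delta N)\big)\ge\tfrac23\log\tfrac N\delta-0.637\ge\tfrac1{12}\log\tfrac N\delta,$$
where the last step uses $N/\delta\ge3$. ∎

**Lemma 5.** *Consider $d\ge2$ spins with all couplings equal to $\beta\ge0$ and all fields equal to $h\ge0$. With $\kappa=(d-1)\beta+h$,*
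$$\Pr(X_1\ne X_2)\le Ce^{-2\kappa}.$$

*Proof.* We may assume $\kappa\ge7$. Relative to the all-plus configuration, the configurations with $y$ minus spins have total weight
$$w_y=\binom dy e^{-2\beta y(d-y)-2hy}.$$
For $y\le d/2$ we have $w_{d-y}\le w_y$. Let $\nu_y\propto w_y$ be a probability distribution on the integers $0\le y\le d/2$, and put $u=\sum_y\nu_yy/d$. Given $y$ minus spins, $X_1\ne X_2$ has probability at most $2\min(y,d-y)/d$. Hence $\Pr(X_1\ne X_2)\le4u$.

The identity $(y+1)w_{y+1}=(d-y)e^{-2\kappa+4\beta y}w_y$ gives
$$u\le\sum_{0\le y\le d/2-1}\nu_y\,e^{-2\kappa+4\beta y}. \tag{13}$$

If $y\le(d-1)/4$, convexity gives
$$e^{4\beta y}\le e^{4\kappa y/(d-1)}\le1+8e^\kappa y/d.$$
These terms contribute at most $e^{-2\kappa}+8e^{-\kappa}u$ to (13).

Each remaining term is at most $\nu_y\le w_y$, and has $y\ge1$ and $d\le4y$. For $1\le y\le d/2$,
$$y(d-y)\ge\frac{(d-1)(y+3)}4,\qquad y\ge\frac{y+3}4.$$
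By concavity, it suffices to check the first inequality at the endpoints. It is an equality at $y=1$, and it reduces to $(d-2)(d-3)\ge0$ at $y=d/2$. Since $\binom dy\le2^d\le16^y$, we get
$$w_y\le16^ye^{-\kappa(y+3)/2}=16e^{-2\kappa}(16e^{-\kappa/2})^{y-1}.$$
As $16e^{-\kappa/2}\le1/2$, these terms sum to at most $32e^{-2\kappa}$. Thus $u\le33e^{-2\kappa}+8e^{-7}u$, which proves the lemma. ∎

### 5.1 The lower bounds of Theorems 1 and 2

The construction is a two-sided version of the weak-edge switch in [3]. Take two disjoint copies of the clique in Lemma 5. Mark distinct vertices $u,u'$ in the first and $v,v'$ in the second. Define two models:

- $R$ adds the edges $uv$ and $u'v'$, each with coupling $\alpha$.
- $R'$ instead adds the edges $uv'$ and $u'v$, each with coupling $\alpha$.

Both have maximum degree $d$, and their graphs differ. Moreover, $R'\propto Re^G$ with
$$G=-\alpha(x_u-x_{u'})(x_v-x_{v'}).$$
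So $|G|\le4\alpha$, and $G$ vanishes unless both marked pairs disagree.

The density of $R$ with respect to the two independent cliques is at most $e^{4\alpha}$. Lemma 5 therefore gives $R(G\ne0)\le Ce^{-4\kappa}$.

Take $N=\lfloor p/(2d)\rfloor$ copies and leave the remaining vertices isolated. Recovering the graph identifies the index in Lemma 4, so it requires
$$n\ge c\,e^{4\kappa}\alpha^{-2}\log(N/\delta).$$

For Theorem 2, the assumption $p\ge4d^2$ gives $N\ge\sqrt p/2$. Hence $\log(N/\delta)\ge c\log(p/\delta)$, as required.

For Theorem 1, take $d=2$, $h=0$ and $\beta=\lambda-\alpha\ge\alpha$. The width is $\lambda$, while $\kappa\ge\lambda-1$ and $N\ge p/8$. This gives the bound for graph recovery. Estimation to within $\alpha/3$ recovers these graphs by thresholding, so the same bound applies to estimation. ∎

### 5.2 Proof of Theorem 3(b)

Let $\gamma=2^t\alpha\le\min(1,\lambda)$. Let $R$ be the product model on $t$ variables with
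$$W_{\{i\}}(1)=-(\lambda-\gamma),\qquad W_{\{i\}}(a)=\lambda-\gamma\quad(a\ne1).$$
Let $R'\propto Re^G$, where $G=\gamma\prod_{i=1}^t1\{x_i=1\}$.

Write $1\{x_i=1\}=1/k+\chi(x_i)$, where $\chi$ sums to zero and $\|\chi\|_\infty=1-1/k$. Expanding the product expresses $G$ as a constant plus centered interactions. Those containing a given vertex have total sup norm at most $\gamma$, so $R'$ has width at most $\lambda$. The top interaction has sup norm $\gamma(1-1/k)^t\ge\alpha$. Thus both models are $\alpha$-identifiable, and their graphs differ.

Finally,
$$R(G\ne0)\le\Big(\frac{e^{-2(\lambda-\gamma)}}{k-1}\Big)^t\le C_tk^{-t}e^{-2t\lambda}.$$
Both claims follow from Lemma 4 with $N=\lfloor p/t\rfloor$, leaving the remaining variables independent and uniform. ∎

## 6. Remaining questions

Two refinements are not settled here. The first is whether the optimal factor $e^{4\lambda}$ can be attained in time $p^2\,\mathrm{poly}(n)$. The second is whether the additive term $k^{t-1}$ in Theorem 3(a) can be removed for very large alphabets while keeping the optimal exponent.

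## References

1. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities.* Oxford University Press, 2013.
2. G. Bresler. Efficiently learning Ising models on arbitrary graphs. STOC 2015.
3. G. Bresler, M. Karzand. Learning a tree-structured Ising model in order to make predictions. *Ann. Statist.* 48, 2020.
4. V. Chernozhukov, D. Chetverikov, M. Demirer, E. Duflo, C. Hansen, W. Newey, J. Robins. Double/debiased machine learning for treatment and structural parameters. *Econometrics J.* 21, 2018.
5. J. Gaitonde, E. Mossel. A unified approach to learning Ising models: beyond independence and bounded width. STOC 2024.
6. L. Hamilton, F. Koehler, A. Moitra. Information theoretic properties of Markov random fields, and their algorithmic applications. NeurIPS 2017.
7. M. Jaggi. Revisiting Frank–Wolfe: projection-free sparse convex optimization. ICML 2013.
8. A. Jayakumar, S. Shukla, M. Vuffray, A. Y. Lokhov, S. Misra. Computationally sufficient statistics for Ising models. arXiv:2602.12449, 2026.
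9. T. Kanamori, S. Hido, M. Sugiyama. A least-squares approach to direct importance estimation. *JMLR* 10, 2009.
10. A. Klivans, R. Meka. Learning graphical models using multiplicative weights. FOCS 2017.
11. A. Y. Lokhov, M. Vuffray, S. Misra, M. Chertkov. Optimal structure and parameter learning of Ising models. *Science Advances* 4, 2018.
12. X. Nguyen, M. J. Wainwright, M. I. Jordan. Estimating divergence functionals and the likelihood ratio by convex risk minimization. *IEEE Trans. Inform. Theory* 56, 2010.
13. N. Santhanam, M. J. Wainwright. Information-theoretic limits of selecting binary graphical models in high dimensions. *IEEE Trans. Inform. Theory* 58, 2012.
14. E. J. Tchetgen Tchetgen, J. M. Robins, A. Rotnitzky. On doubly robust estimation in a semiparametric odds ratio model. *Biometrika* 97, 2010.
15. M. Vuffray, S. Misra, A. Y. Lokhov, M. Chertkov. Interaction screening: efficient and sample-optimal learning of Ising models. NeurIPS 2016.
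16. M. Vuffray, S. Misra, A. Y. Lokhov. Efficient learning of discrete graphical models. NeurIPS 2020.
17. S. Wu, S. Sanghavi, A. G. Dimakis. Sparse logistic regression learns all discrete pairwise graphical models. NeurIPS 2019.
18. L. Xue, H. Zou, T. Cai. Nonconcave penalized composite conditional likelihood estimation of sparse Ising models. *Ann. Statist.* 40, 1403–1429, 2012.
19. H. Zou, R. Li. One-step sparse estimates in nonconcave penalized likelihood models. *Ann. Statist.* 36, 2008.
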